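# On Modular Invariance of the Toda Coulomb Gas and Exact S Duality of $\mathcal N=2^*$ $SU(N)$ Gauge Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the four-sphere partition function of $\mathcal N=2^*$ $SU(N)$ gauge theory is covariant under $SL(2,\mathbb Z)$ for every $N$, at finite mass, squashing and coupling. Equivalently, the torus one-point function of a semi-degenerate Toda field, defined by its conformal block expansion, is modular. We also show that the instanton series converges in the unit disk for all positive squashing parameters, including the round sphere.

## I. Introduction

Montonen–Olive duality [1] compares a gauge theory at weak and at strong coupling, so testing it requires a quantity known at all couplings. Localization provides one: the partition function on a round or squashed four-sphere [2,3]. The answer is an integral over a product of two instanton series, and it shows no sign of a symmetry under $\tau\to-1/\tau$.

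The AGT correspondence [4] identifies this integral with a Liouville or Toda correlator. Nanopoulos and Xie [5] used it to read off S duality from crossing symmetry for $SU(2)$ with four flavors. They also compared the $\mathcal N=4$ $SU(N)$ theory with the torus partition function of $N-1$ free bosons. An adjoint mass turns the latter into an interacting one-point function, whose modularity has to be proved.

For $N=2$ this was done by Hadasz, Jaskólski and Suchanek [6], and it also follows from the probabilistic construction of Liouville theory [7]. For $N\ge3$ the transformation law has been stated as an expectation [8]. It is supported by modular anomaly equations in the mass expansion [9] and by results on integrated correlators [10], but we know of no proof at finite mass. Even convergence is an issue. Le Floch [11] proved it in the unit disk for $b^2\notin[0,\infty)$, where $b$ is the squashing parameter, while the sphere requires $b>0$.

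Here we prove both convergence and S duality for all $N$. The result is Eq. (19). At a discrete set of masses, the continued partition function is a manifestly modular Coulomb gas integral. These masses determine its entire small-$b$ expansion, and we show that this expansion determines the function.

Continuation in the number of screening charges is an idea of Goulian and Li [12]. The leading small-$b$ limit of the torus block, in a different scaling of the internal momentum, is studied in [13]. Besides textbook facts we use two published results: an integral of Fateev and Litvinov [14], and the five-dimensional AGT theorem of Fukuda, Ohkubo and Shiraishi [15].

## II. Modular Invariance and Factorization in Conformal Field Theory

Let $\varepsilon_i$ be the standard basis of $\mathbb R^N$, $\mathbf 1=\sum\varepsilon_i$ and $\mathfrak h=\mathbf 1^\perp$. The simple roots are $e_i=\varepsilon_i-\varepsilon_{i+1}$, and $\rho$ is the Weyl vector. For $x\in\mathfrak h_{\mathbb C}$ we write $x_{ij}=x_i-x_j$ and $x^2=(x,x)$, and $|x|$ is the Hermitian norm. On a contour parallel to $i\mathfrak h$, $dx$ is the Lebesgue measure of $\operatorname{Im}x$. We put $q=e^{2\pi i\tau}$, $T=2\pi\tau_2$, $(v;q)=\prod_{j\ge0}(1-vq^j)$, $\phi=(q;q)$ and

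$$Q=b+b^{-1},\qquad \delta=\mu(Q-\mu),\qquad h=\tfrac{N-1}{2}(1+N\delta).\tag{1}$$

In this section $\mu=-kb$ with $k$ a positive integer, and $b>0$ is small depending on $k$ and $N$.

Place the charge $\alpha_0=\mu(N\varepsilon_1-\mathbf 1)$ at $w_0=1$. Add $n=kN(N-1)/2$ screening charges [16] $\alpha_p$ at points $w_p$, with $k(N-i)$ of them equal to $be_i$. The total charge vanishes. Define

$$U=\prod_{p\ge1}w_p^{-(x,\alpha_p)-b^2}\prod_{0\le p<p'}(w_p-w_{p'})^{-(\alpha_p,\alpha_{p'})},$$

$$\Theta=\prod_{0\le p<p'}\left[\frac{(qw_p/w_{p'};q)\,(qw_{p'}/w_p;q)}{\phi^2}\right]^{-(\alpha_p,\alpha_{p'})}=\sum_Kq^K\Theta_K(w).$$

Each $\Theta_K$ is a Laurent polynomial. We write $|U|^2=U(w)U(\bar w)$, without conjugating $x$, and $dw=\prod_{p\ge1}d^2w_p/|w_p|^2$. The torus Coulomb gas is

$$I_k(\tau)=\int_{i\mathfrak h}dx\,e^{Tx^2}\int_{1<|w_p|<|q|^{-1}}dw\,|U|^2|\Theta|^2.\tag{2}$$

**Modular invariance.** With $w_p=e^{2\pi iz_p}$, the Gaussian integral over $x$ gives

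$$I_k\propto\tau_2^{-\frac{N-1}2}\int\prod_{p\ge1}d^2z_p\prod_{p<p'}E(z_p-z_{p'})^{-2(\alpha_p,\alpha_{p'})},\qquad E(z)=\left|\frac{\theta_1(z)}{\theta_1'(0)}\right|e^{-\pi(\operatorname{Im}z)^2/\tau_2}.$$

The function $E$ is doubly periodic. A modular transformation divides $z$ by $c\tau+d$ and $E$ by $|c\tau+d|$. By neutrality, the $z$ integral is multiplied by $|c\tau+d|$ to the power $-2n-\sum_{p\ge0}\alpha_p^2=N(N-1)\delta$. Therefore

$$\tau_2^{\,h}I_k(\tau)\ \text{ is }SL(2,\mathbb Z)\text{ invariant}.\tag{3}$$

**Integrals over the plane.** Let $R$ be a rational function with poles only at $w_p=0$ and $w_p=w_{p'}$, and let $\tilde R$ be a Laurent polynomial. Set

$$\langle R,\tilde R\rangle=\int_{\mathbb C^n}dw\,|U|^2R(w)\tilde R(\bar w).$$

The integrand is defined as a distribution on $(\mathbb P^1)^n$ by continuation in the exponents of $U$, treated as independent variables [17].

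After the collision loci are blown up, the singular factors have the form $|v|^{2c}v^{-j}\bar v^{-j'}$. Such a factor has a pole only when $c-j$ and $c-j'$ are both negative integers. For a cluster away from $0$ and $\infty$ we have $c=O(b^2)$ and $j'\le0$. For a cluster $S$ at $0$ or $\infty$ we have $c=\pm\sum_{p\in S}(x,\alpha_p)+O(b^2)$ modulo integers. So the pairing is regular for generic $x$, and everywhere in the tube

$$\operatorname{Re}x=X_k\rho+O(b),\qquad X_k=\frac1{16Nnb}.\tag{4}$$

By Stokes' theorem it vanishes if $RU$ is a sum of derivatives $w_p\partial_{w_p}(R_pU)$.

Fateev and Litvinov evaluated $\langle1,1\rangle$. Take Eq. (1.38) of [14] with $s_i=ki$ and generic momenta $Q\rho\pm x$. After exchanging the points $1,\infty$ and reversing the Dynkin diagram, it reads

$$\langle1,1\rangle=C_k(b)\prod_{i\ne j}\prod_{r=1}^k\gamma(bx_{ij}-rb^2),\qquad\gamma(z)=\frac{\Gamma(z)}{\Gamma(1-z)},\tag{5}$$

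where $C_k(b)$ is nonzero and independent of $x$.

**Cutting the torus.** We now show that

$$I_k(\tau)=\int_{X_k\rho+i\mathfrak h}dx\,e^{Tx^2}\sum_{K,\bar K\ge0}q^K\bar q^{\bar K}\langle\Theta_K,\Theta_{\bar K}\rangle.\tag{6}$$

The inner integral in (2) is entire in $x$, so we first move the contour into the tube (4). Split the $w$ integral into radial orderings. In each ordering relabel the points so that $1=|w_0|<\dots<|w_n|$, and put

$$w_{n+1}=q^{-1},\qquad y_j=w_j/w_{j+1},\qquad|y_j|=e^{-t_j},\qquad x^{(j)}=x+\alpha_0+\dots+\alpha_j.$$

Then $\prod_{j=0}^ny_j=q$, and neutrality gives

$$e^{Tx^2}|U|^2|\Theta|^2=e^{\sum_jt_j(x^{(j)})^2}\,\Phi(y)\Phi(\bar y),\qquad\Phi=\prod_{p<p'}\left[\frac{(v;q)(q/v;q)}{\phi^2}\right]^{-(\alpha_p,\alpha_{p'})},\tag{7}$$

where $v=y_p\cdots y_{p'-1}$. The power series $\Phi=\sum\Phi_{\mathbf K}\prod y_j^{K_j}$ depends only on the cyclic order of the charges.

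The angular integrals force $K_j-\bar K_j$ to be independent of $j$. Put $L_j=K_j+\bar K_j$ and $E_j=L_j-(x^{(j)})^2$. The radial integrals are

$$\int_{t_j\ge0,\ \sum t_j=T}e^{-\sum t_jE_j}\,d^nt=\sum_{j=0}^ne^{-TE_j}\prod_{l\ne j}\frac1{E_l-E_j}.\tag{8}$$

We need each of these $n+1$ terms to be summable separately. The difference $x^{(l)}-x^{(j)}$ is $\pm b$ times a sum of $|l-j|$ simple roots. Hence, in the tube,

$$\operatorname{Re}(E_l-E_j)=L_l-L_j\mp\frac{|l-j|}{8Nn}+O(b^2),\qquad\text{so}\qquad\frac1{|E_l-E_j|}\le C\,\frac{1+L_j}{1+L_l}.$$

It therefore suffices to bound $\sum|\Phi_{\mathbf K}\Phi_{\bar{\mathbf K}}|\,e^{-TL_j/2}\prod_{l\ne j}(1+L_l)^{-1}$. Majorize every factor $(1-\text{monomial})^c$ of $\Phi$ by $(1-\text{monomial})^{-|c|}$, and write $(1+L)^{-1}=\int_0^\infty e^{-(1+L)t}dt$. The sum is then at most

$$C\prod_{l\ne j}\int_0^\infty dt_l\,e^{-t_l}(1-e^{-t_l})^{-Cb^2}<\infty.$$

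The same majorant justifies the termwise integration in (8).

In the $j$th term we may now shift the contour by $O(b)$ and rename $x^{(j)}$ as $x$. The exponential and the angular phase combine into $e^{Tx^2}q^{K_j}\bar q^{\bar K_j}$. The product in (8) is the continuation of $\prod_{l\ne j}\int_0^\infty dt_l\,e^{-t_l(E_l-E_j)}$. By (7), this is the contribution to (6) of the radial order $j+1,\dots,n,0,\dots,j$ on the plane.

This continuation agrees with the one defining $\langle\ ,\ \rangle$. Indeed, each monomial of $\Theta_K(w)\Theta_{\bar K}(\bar w)$ has an absolutely convergent integral on an open set of exponents: take those of $1-w_p$ slightly negative, those of the other differences near zero, and adjust those of $w_p$. There the two definitions coincide, and the majorant continues the series meromorphically.

Finally, a cyclic order with a marked gap is the same thing as a linear order. Summing over cyclic orders and gaps proves (6).

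## III. The $\mathcal N=2^*$ Theory in Four Dimensions

Up to a factor independent of $\tau$, the partition function on the squashed sphere is [2,3]

$$Z(\tau)=\int_{i\mathfrak h}dx\,e^{Tx^2}\prod_{i<j}\Omega(x_{ij})\;Z_{\rm inst}(x;q)\,Z_{\rm inst}(x;\bar q).\tag{9}$$

The adjoint mass $m$ enters through $\mu=Q/2+im$, and the round sphere is $b=1$. We allow all parameters in the connected domain

$$\mathcal D=\{(b,\mu):\ \operatorname{Re}b>0,\ \ 0<\operatorname{Re}\mu<\operatorname{Re}Q\}.$$

The one-loop factor is $\Omega(y)\propto\Upsilon(y)\Upsilon(-y)/[\Upsilon(\mu+y)\Upsilon(\mu-y)]$. Using the integral representation of $\Upsilon$, we normalize it as

$$\Omega(y)=-y^2\exp\left[2\int_0^\infty\frac{dt}t(\cosh yt-1)\frac{e^{-\mu t}+e^{-(Q-\mu)t}-e^{-bt}-e^{-t/b}}{(1-e^{-bt})(1-e^{-t/b})}\right].\tag{10}$$

The fraction is bounded and decays exponentially. So $\Omega$ grows at most polynomially on the imaginary axis, locally uniformly in $\mathcal D$.

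The instanton factor is a sum over $N$-tuples of Young diagrams [18]:

$$Z_{\rm inst}=\sum_Kq^KZ_K,\qquad Z_K=\sum_{|\vec Y|=K}\ \prod_\chi\Big(1-\frac\mu\chi\Big).\tag{11}$$

For each pair $i,j$ and each box of $Y_i$, the product contains the weight

$$\chi=x_{ij}-b\,\mathrm{leg}_{Y_j}+b^{-1}(\mathrm{arm}_{Y_i}+1)$$

and its partner $Q-\chi$. We remove the abelian contribution by defining

$$H(q)=\phi^{N(1-\delta)}Z_{\rm inst}(x;q),\qquad\hat Z=|\phi|^{2N(1-\delta)}Z.$$

**Poles.** Each of the $2NK$ weights has the form $x_{ij}+rb+r'/b$ with $|r|,|r'|\le K$. Most of the corresponding poles cancel. For $b\ne0$, the poles of $Z_K$ lie on

$$x_{ij}+rb+r'/b=0,\qquad i\ne j,\quad1\le r,r'\le K.\tag{12}$$

We recall the reason for this known fact. $Z_K$ is an equivariant integral over the instanton moduli space, which maps properly to the affine ADHM quotient [18]. Its denominator therefore divides a product of weights of generators of the invariant ring. These weights are $rb+r'/b$ with $r,r'\ge0$, and $x_{ij}+rb+r'/b$ with $r,r'\ge1$. Every factor of the denominator must also occur in (11), which leaves only $b^{\pm1}$ and (12).

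**Growth.** Fix $S>0$ and $0<\theta<\pi/2$. There is a constant $C$ such that

$$|Z_K|\le e^{CK^{3/4}}\tag{13}$$

in both of the following regions:

- (a) $|\arg b|\le\theta$, $\ |Q\mu|\le S$, $\ |\operatorname{Re}x_{ij}|\le\frac14|Q|\cos\theta$;
- (b) $K|b|^2\le\frac18$, $\ |\mu|\le S|b|$, $\ |bx_{ij}|\le\frac14$, with $\arg b$ arbitrary.

The proof combines box counting, as in [11], with two uses of the maximum principle.

Suppose first that the numbers $rb+r'/b$ with $|r|,|r'|\le K$ are at mutual distances at least $d$. Suppose also that $|\mu|\le S'd$, and that the linear forms in (12) have modulus at least $d$.

Replace $x$ by $x+\zeta\rho$ with $|\zeta|\le d/4N$. This disk contains no pole of $Z_K$. For each pair $i\ne j$, at most one of the numbers $x_{ij}+rb+r'/b$ has modulus below $d/2$. Hence there is a circle $|\zeta|=\text{const}$ in the disk on which every weight has modulus at least $c_Nd$.

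A given label $(i,j,r,r')$ occurs $O(\sqrt K)$ times among the weights of one $\vec Y$. To see this, note that boxes with the same arm in $Y_i$ lie in distinct rows. If they also have the same leg in $Y_j$, their columns in $Y_j$ have distinct lengths. There are at most $\sqrt{2K}+1$ such lengths.

On the circle, the weights with $|\chi|\le K^{1/4}d$ thus contribute $O(\sqrt K\cdot K^{1/4})$ to $\sum d/|\chi|$. The others contribute at most $2NK\cdot K^{-1/4}$. There are $e^{O(\sqrt K)}$ tuples, so (13) holds on the circle, and hence at its center.

This proves (b), with $d=|b|$. It also proves (a) on the rays $\arg b=\pm\theta$, with $d=\frac12\sin2\theta\,\min(|b|,|b|^{-1})$. Here we use that in region (a) the forms (12) have real part at least $\frac34\operatorname{Re}Q$.

For a point inside region (a), consider the family

$$Q'=b'+1/b',\qquad\mu'=\mu Q/Q',\qquad x'=i\operatorname{Im}x+(Q'/Q)\operatorname{Re}x,\qquad|\arg b'|\le\theta.$$

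It stays in region (a), so $Z_K$ is a rational function of $b'$ without poles in the sector. This function obeys (13) on the two rays, and is therefore finite at $0$ and $\infty$. The maximum principle gives (13) at $b'=b$.

It follows that $\sum_Kq^KZ_K$ converges for $|q|<1$ whenever $\operatorname{Re}b>0$, uniformly in $x\in i\mathfrak h$. The integral (9) thus exists for every $\tau$ and is holomorphic on $\mathcal D$.

## IV. S Duality from the Coulomb Gas

**The AGT dictionary.** We first connect the two preceding sections. Take currents $J_j(z)=\sum_lJ_{j,l}z^{-l}$ with $[J_{j,l},J_{j',l'}]=-l\,\delta_{jj'}\delta_{l+l',0}$. They act on Fock spaces $F_x$, where $J_{j,0}=x_j$. With $D=z\partial_z$, define

$$\mathcal M(z)=\;:\!(QD+J_1)\cdots(QD+J_N)\!:\,,\qquad\mathcal M(z)z^\xi=\sum_l\mathcal M_l(\xi)z^{\xi-l},$$

$$E_\pm(\beta;w)=\exp\Big(\pm\sum_{l>0}\frac{(\beta,J_{\pm l})}lw^{\mp l}\Big),\qquad V_\beta(w)=w^{-(x,\beta)-\beta^2/2}E_-E_+:F_x\to F_{x+\beta}.$$

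We use two standard facts about W-algebras [19]. For generic $x$, the negative modes of $\mathcal M$ generate $F_x$ and the positive modes generate its dual. Also, $[\mathcal M_l(\xi),V_{be_i}(w)]$ is a total derivative $w\partial_w(\cdots)$.

Let $f=1-1/z$, and consider operators $\mathcal V:F_x\to F_{x+(\mu-Q)\mathbf 1}$ satisfying

$$f\,\mathcal M(z)\,\mathcal V=\mathcal V\,\mathcal M(z)\circ f.\tag{14}$$

In modes this says $[\mathcal M_l(\xi),\mathcal V]=\mathcal M_{l-1}(\xi)\mathcal V-\mathcal V\mathcal M_{l-1}(\xi-1)$. For generic $x$ it expresses every matrix element through those of lower total level. So $\mathcal V$ is determined by its vacuum element. When that element is one,

$$\operatorname{Tr}\,q^{\rm level}\,\mathcal V=Z_{\rm inst}(x;q).\tag{15}$$

This is the four-dimensional limit of the main theorem of [15]; see [20] for related results. That paper has currents $X^{(j)}(z)$, depending on parameters $\mathsf q,\mathsf t$ and spectral parameters $u$, given by

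$$\sum_{j=0}^N(-1)^jX^{(j)}(z)(\mathsf q/\mathsf t)^{jD}=\;:\!\prod_{j=1}^N\big(1-u_j\Lambda^{(j)}(z)(\mathsf q/\mathsf t)^D\big)\!:\,,\tag{16}$$

where the $\Lambda^{(j)}$ are free-field vertex operators. It constructs the operator $F_u\to F_v$ with vacuum element one that obeys

$$(1-1/z)X^{(j)}(z)\mathcal V=(1-(\mathsf t/\mathsf q)^j/z)\mathcal VX^{(j)}(z).$$

Its matrix elements in the generalized Macdonald basis are explicit monomials times the Nekrasov products $\prod_{i,j}N_{Y_iY'_j}(\mathsf qv_i/\mathsf tu_j)$. The norms of the basis vectors are given by the same products at $v=u$, $\vec Y'=\vec Y$.

Put $\mathsf q=e^{\hbar/b}$, $\mathsf t=e^{-\hbar b}$, $u_j=e^{\hbar x_j}$ and $v=e^{\hbar(\mu-Q)}u$. As $\hbar\to0$, the normalized diagonal entries tend to the summands of (11). Also $u_j\Lambda^{(j)}=1+\hbar J_j+O(\hbar^2)$. Hence $(-\hbar)^{-N}$ times (16) tends to $\mathcal M$, and it satisfies (14) exactly. The recursion for the matrix elements is continuous at $\hbar=0$, because the modes of $\mathcal M$ generate $F_x$ and its dual. This gives (15).

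We next solve (14) by screening. Let $\beta=N\mu\varepsilon_1$ and $\beta'=\beta-Q\mathbf 1$, and define $V_0=E_-(\beta;1)E_+(\beta';1):F_x\to F_{x+\beta'}$. Put $g=Df/f=1/(z-1)$.

Normal ordering replaces $J$ by $J+\beta'+\beta g$ in $\mathcal MV_0$, and by $J+\beta'+\beta'g$ in $V_0\mathcal M$. Moving $f$ to the left adds $Qg\mathbf 1$ to the latter, so the two sides of (14) are the same rational function. It has no pole at $z=1$, since $\beta g$ occurs only in the leftmost factor of $\mathcal M$ and $fg=1/z$. Thus $V_0$ obeys the relation (14).

Now let $\mu=-kb$. The product $V_0\prod_{p\ge1}V_{\alpha_p}(w_p)$ maps $F_x$ to $F_{x+(\mu-Q)\mathbf 1}$ and obeys (14) up to total derivatives. It equals $U\mathcal O(w)$, where $\mathcal O$ is the normal ordered oscillator part. Consequently $\langle\mathcal O,\tilde R\rangle=\langle1,\tilde R\rangle\,\mathcal V$. The oscillator trace is

$$\operatorname{Tr}q^{\rm level}\mathcal O=\phi^{-N}\exp\sum_{l>0}\frac{q^l\big(\beta+\sum_{p\ge1}\alpha_pw_p^l,\ \beta'+\sum_{p\ge1}\alpha_pw_p^{-l}\big)}{l(1-q^l)}=\phi^{N(\delta-1)}\Theta.$$

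Applying (15) once in $w$ and once in $\bar w$, we obtain

$$\sum_{K,\bar K}q^K\bar q^{\bar K}\langle\Theta_K,\Theta_{\bar K}\rangle=\langle1,1\rangle\,H(q)H(\bar q).\tag{17}$$

Together with (5) and (6) this gives, up to a nonzero factor independent of $\tau$,

$$I_k(\tau)\propto\int_{X_k\rho+i\mathfrak h}dx\,e^{Tx^2}H(q)H(\bar q)\prod_{i\ne j}\prod_{r=1}^k\gamma(bx_{ij}-rb^2).\tag{18}$$

The inversion $w_p\to1/w_p$ in (17) shows that $Z_K(-x)=Z_K(x)$ at every $\mu=-kb$, hence for all $\mu$. The pairing of weights makes $Z_K$ invariant under $\mu\to Q-\mu$. So for real $b$ and $m$ the two instanton factors in (9) are complex conjugates, as in [2,3].

We can now state the transformation law.

**Theorem.** *For every $N\ge2$, every $(b,\mu)\in\mathcal D$ and every $\gamma\in SL(2,\mathbb Z)$ with bottom row $(c,d)$,*

$$\boxed{\ \hat Z(\gamma\tau)=|c\tau+d|^{(N-1)\left(1+N\mu(Q-\mu)\right)}\,\hat Z(\tau)\ }\tag{19}$$

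*Equivalently, $\tau_2^{\,h}\,|\phi(q)|^{2N(1-\delta)}Z(\tau)$ is modular invariant.*

For the proof we put $\mu=sb$ with $s$ real, and let $b$ vary in the sector

$$\Sigma=\{0<|b|\le b_0,\ \ |\arg b|\le\pi/3\}.$$

The small radius $b_0$ and all constants may depend on $N,s,\tau$.

**Step 1: one integral for both signs of $s$.** Define

$$\kappa(z)=\frac{2\sinh\frac{sz}2\sinh\frac{(s-1)z}2}{\sinh\frac z2},\qquad\nu(z)=\frac{\sinh\big((\frac12-s)z\big)}{\sinh\frac z2}-1+2s,$$

$$A(y)=2\int_0^\infty\frac{dt}t\,\frac{\cosh yt-1}{e^{t/b}-1}\,\kappa(bt),\qquad B(y)=\int_0^\infty\frac{dt}t\,e^{-yt}\nu(bt).$$

With $h_0=\frac{N-1}2(1+Ns)$, set

$$\mathcal Z(\tau)=T^{h_0}\int_{X\rho+i\mathfrak h}dx\,e^{Tx^2}\,G\prod_{i<j}x_{ij}^{2s},\qquad G=T^{h-h_0}H(q)H(\bar q)\prod_{i<j}e^{A(x_{ij})+B(x_{ij})},\tag{20}$$

where $1\le X\le1/(16N|b|)$.

For $|\arg z|\le\pi/3$, both $\kappa$ and $\nu$ are bounded by $C|z|e^{C|z|}$. On these contours, therefore, $|B|\le C$ and $|A|\le C|b|^4|x|^2$. The factors $H$ are bounded, by (13) in region (a). Hence

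$$|G|\le Ce^{T|x|^2/2}.\tag{21}$$

So $\mathcal Z$ is independent of $X$ and holomorphic in $b$.

For real $b$ and $u=y/b$, Malmstén's formula for $\log\Gamma$ gives

$$u^{2s}e^{B(y)}=\frac{u\,\Gamma(u+s)}{\Gamma(u+1-s)}=\frac{\Gamma(s+u)\Gamma(s-u)}{\Gamma(u)\Gamma(-u)}\cdot\frac{\sin\pi(u-s)}{\sin\pi u}.\tag{22}$$

At $s=-k$ this equals $\prod_{r=1}^k(u^2-r^2)^{-1}$, and $\kappa(z)=2\sum_{r=1}^k\sinh rz$. Malmstén's formula then gives

$$y^{-2k}e^{A(y)+B(y)}\propto\prod_{r=1}^k\gamma(by-rb^2)\,\gamma(-by-rb^2).$$

Comparing with (18) and (3), we find:

*For $s=-k$ and small $b>0$, $\mathcal Z\propto\tau_2^hI_k$ is modular invariant.*

Now let $0<s<1/N$. The fraction in (10) equals

$$\frac{e^{-\mu t}-e^{-bt}}{1-e^{-bt}}+\frac{\kappa(bt)}{e^{t/b}-1},\qquad\text{so}\qquad\Omega(y)=\frac{b^2}{\Gamma(s)^2}\,\frac{\Gamma(s+u)\Gamma(s-u)}{\Gamma(u)\Gamma(-u)}\,e^{A(y)}.$$

Insert into (9) Macdonald's identity [21], with $u_{ij}=x_{ij}/b$:

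$$\sum_{\sigma\in S_N}\prod_{i<j}\frac{\sin\pi(u_{\sigma(i)\sigma(j)}-s)}{\sin\pi u_{\sigma(i)\sigma(j)}}=\prod_{j=1}^N\frac{\sin\pi js}{\sin\pi s}\ne0.$$

The integrand of (9) is symmetric, so the $N!$ terms contribute equally. Each contains a product of the functions (22), which are holomorphic for $\operatorname{Re}u\ge0$. The contour can therefore be moved to $X\rho+i\mathfrak h$, and we find:

*For $0<s<1/N$ and small $b>0$, $\mathcal Z$ is a nonzero, $\tau$-independent multiple of $\tau_2^h\hat Z$.*

**Step 2: the expansion in $b$.** Let $\sum G_l(x)b^l$ be the formal expansion of $G$ at fixed $x$ and $s$. Let $c_l(s,\tau)$ be the integral (20) with $G$ replaced by $G_l$. We claim that for integers $1\le P\le(16N|b|)^{-2}$ and $b\in\Sigma$,

$$\Big|\mathcal Z-\sum_{l<P}c_l\,b^l\Big|\le C\big(C\sqrt P\,|b|\big)^P.\tag{23}$$

Choose the contour $X=\sqrt P$, on which $|x|\ge|\rho|\sqrt P$. First suppose that $|bx|\le\eta_0$, with $\eta_0$ small. We show that each ingredient $F$ of $G$ satisfies

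$$\Big|F-\sum_{l<j}F_l\,b^l\Big|\le C(C|bx|)^j,\qquad0\le j\le P.\tag{24}$$

We use the following consequence of Cauchy's inequalities. Suppose a function is holomorphic on $|b'|\le R$ and bounded by $M$, both there and at the point $b$. Then its Taylor remainder of order $j$ at $b$ is at most $3M(2|b|/R)^j$, whether or not $b$ lies in the disk.

- **The instanton factor.** By (13), with region (b) for the disk and region (a) for the point $b$, this applies to $Z_K$ with $M=e^{CK^{3/4}}$ and $R=\eta_0/(|x|+\sqrt K)$. Then (24) follows from
$$\sum_K|q|^Ke^{CK^{3/4}}(|x|+\sqrt K)^j\le C^{j+1}(|x|+\sqrt j)^j.$$

- **The function $A$.** Substitute $t\to bt$. The integrand becomes $2(\cosh(byt)-1)\kappa(b^2t)/[t(e^t-1)]$ on the ray $\arg t=-\arg b$. At fixed $t$ the same argument applies, with $M=Ce^{-|t|/4}$ and $R=\eta_0/(|x|+\sqrt{|t|})$. The integrals of the Taylor coefficients do not depend on the ray.

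- **The function $B$.** For $j\ge1$ the remainder of $\nu(z)$ is at most $C|z|^je^{C|z|}$. Since $\operatorname{Re}x_{ij}\ge\sqrt P$, the remainder of $B$ is at most $C\,j!\,(2|b|/\sqrt P)^j\le C(2|b|\sqrt P)^j$.

- **The powers of $\phi$ and $T$.** These are entire in $b$ and independent of $x$.

Estimate (24) implies $|F_l|\le C(C|x|)^l$. The truncated series are therefore uniformly bounded on a disk of radius $c/|x|$. Now $G$ is an entire function of its ingredients. Replacing them by their truncations and using Cauchy's inequalities on this disk proves (24) for $G$, after decreasing $\eta_0$.

For $|bx|>\eta_0$ we use (21) and the bound $|G_l|\le C(C|x|)^l$ instead. On the whole contour, then,

$$\Big|G-\sum_{l<P}G_lb^l\Big|\le Ce^{T|x|^2/2}(C|bx|)^P.$$

Since $|e^{Tx^2}|=e^{2TP\rho^2-T|x|^2}$, integration gives (23).

**Step 3: the dependence on $s$.** We show that

$$G_l=g_l(x,s)\prod_{i<j}x_{ij}^{-2l},\tag{25}$$

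where $g_l$ is polynomial in $x$ and $s$ and symmetric in $x$. For the factors containing $A$ and $B$ this is immediate, because $\nu$ is even. For $H$ we need a bound on the degree in $s$ that is independent of the instanton number.

Put $a=bx$ and $\epsilon=b^2$. The factors in (11) become $1-s\epsilon/(a_{ij}+r\epsilon+r')$. Let $m_{i,p}$ be the number of rows of length $p$ in $Y_i$. The factors with $i=j$ and $r'=0$ multiply to $\prod_{i,p}(1-s)_{m_{i,p}}/m_{i,p}!$.

In each remaining factor, the coefficient of $\epsilon^l$ in the logarithm is a polynomial of degree $l$ in $(s,r)$. For a fixed row length and column, $r$ runs over an interval whose ends are linear in the $m_{i,p}$. Summing over $r$ raises the degree by one. So the coefficient of $\epsilon^l$ in the product of these factors has degree at most $2l$ in $s$ and the $m_{i,p}$ together.

Next,

$$\sum_m\frac{(1-s)_m}{m!}\,m^dz^m=(1-z)^{s-1}\times(\text{a polynomial of degree }d\text{ in }s).$$

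With $z=q^p$, the prefactors multiply to $\phi^{N(s-1)}$. This cancels against the factor $\phi^{N(1-\delta)}$ in $H$, up to $\phi^{-Ns(1-s)\epsilon}$. Hence the coefficient of $q^K\epsilon^l$ in $H$ has degree at most $2l$ in $s$, for every $K$.

By (12), the coefficient of $q^K$ is regular at $a=\epsilon=0$. Its coefficient of $b^l$ at fixed $x$ thus has degree at most $l$ in $x$ and in $s$. The sum over $K$ converges in this finite-dimensional space by Step 2. This proves (25).

Now define

$$M(\lambda)=\int_{X\rho+i\mathfrak h}dx\,e^{x^2}\prod_{i<j}x_{ij}^{2\lambda},$$

which is entire in $\lambda$. For $\lambda>0$ we can let $X\to0$. The phases of the $N!$ chambers add up to $\prod_j(\sin\pi j\lambda/\sin\pi\lambda)$. Mehta's integral [22] and the reflection formula give

$$M(\lambda)=\pi^{\frac{N-1}2}\,2^{-\lambda N(N-1)/2}\prod_{j=1}^N\frac{\Gamma(1-\lambda)}{\Gamma(1-j\lambda)}.$$

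In particular, $M(\lambda)\ne0$ for $\lambda<0$.

Insert a symmetric homogeneous polynomial $p$ of degree $d>0$ into this integral. Integration by parts replaces it by

$$-\frac1{2d}\Big(\nabla^2+2\lambda\sum_{i<j}\frac{\partial_i-\partial_j}{x_{ij}}\Big)p,$$

which is a symmetric polynomial of degree $d-2$. By induction the result is $M(\lambda)$ times a polynomial in $\lambda$. The rescaling $x\to x/\sqrt T$ cancels $T^{h_0}$ in (20), so

$$c_l(s,\tau)=M(s-l)\,\Pi_l(s,\tau),\qquad\Pi_l\text{ polynomial in }s.\tag{26}$$

**Step 4: removing the remainder.** At $s=-k$, Step 1 and (23) show that every $c_l$ is modular invariant. Since $M(-k-l)\ne0$, the polynomial $\Pi_l(s,\gamma\tau)-\Pi_l(s,\tau)$ vanishes at every negative integer. It therefore vanishes identically.

Fix $0<s<1/N$. All expansion coefficients of $\mathcal Z(\gamma\tau)-\mathcal Z(\tau)$ are zero. Taking $P=\lfloor c|b|^{-2}\rfloor$ in (23), with $c$ small, gives

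$$|\mathcal Z(\gamma\tau)-\mathcal Z(\tau)|\le Ce^{-c'/|b|^2},\qquad b\in\Sigma.$$

In the variable $\zeta=b^{-2}$, the sector $\Sigma$ contains the half-plane $\operatorname{Re}\zeta\ge b_0^{-2}$. A holomorphic function on a half-plane that is $O(e^{-c'|\zeta|})$ vanishes identically [23]. This is the principle behind Watson's uniqueness theorem for Borel sums.

By Step 1, (19) holds for $\mu=sb$ with $0<s<1/N$ and small $b>0$. Analyticity in $b$ extends it to all $b>0$. These points form an open subset of the real $(b,\mu)$ plane. Both sides of (19) are holomorphic on the connected domain $\mathcal D$, so (19) holds throughout $\mathcal D$. ∎

**Consequences.** In Toda language, $|\eta(\tau)|^{2-2N}\hat Z$ is the torus one-point function of the semi-degenerate field of dimension $\Delta=\frac12N(N-1)\delta$. The theorem says that it has modular weight $(\Delta,\Delta)$.

Two limits are elementary. As $\mu\to0$ we have $H\to1$ and $\Gamma(s)^2\Omega\to b^2$, so the rescaled one-point function becomes $(\sqrt{\tau_2}\,|\eta|^2)^{1-N}$. This is the free-boson expression used in [5]. At $\mu=b$ the integral is the Gaussian matrix model, so $Z\propto\tau_2^{-(N^2-1)/2}$. This agrees with the value $h=(N^2-1)/2$.

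For real $b$ and $m$, the function $\hat Z$ is positive and $\delta=Q^2/4+m^2$. Differentiating (19) gives the transformation of every derivative of $\log Z$ in $m$ and $b$. For example, $\partial_m^r\log Z$ is modular invariant for all $r\ge3$. So is $\Delta_\tau\log Z$, together with all its derivatives in $m$ and $b$, where $\Delta_\tau=\tau_2^2(\partial_{\tau_1}^2+\partial_{\tau_2}^2)$. The integrated correlators of [10] are special cases.

There is also an exact sum rule. Near the cusp $H=1+O(q)$ uniformly in $x$, so $\partial_{\tau_2}\log(\tau_2^h\hat Z)=O(1/\tau_2)$. The Laplacian of the invariant function $\log(\tau_2^h\hat Z)$ therefore integrates to zero over the fundamental domain $\mathcal F$. Since $\log|\phi|$ is harmonic,

$$\frac3\pi\int_{\mathcal F}\frac{d^2\tau}{\tau_2^2}\,\Delta_\tau\log Z=\frac{N-1}2\left[1+N\Big(\frac{Q^2}4+m^2\Big)\right].\tag{27}$$

Applying $\frac14\partial_m^2$ gives $N(N-1)/4$. This is the average of the integrated correlator found by Collier and Perlmutter [24], which provides an independent check of the weight in (19).

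## V. Conclusion

Starting from the localization formula, we have proved that the $\mathcal N=2^*$ $SU(N)$ partition function converges at every coupling and obeys S duality at finite mass and squashing. For $N=2$ this gives another proof of a known result. For $N\ge3$ it establishes the expected law without assuming that Toda theory is consistent.

Two related problems are not settled here. One is the chiral statement that a single torus block transforms with the $T[SU(N)]$ kernel [8]. The other is crossing symmetry for $SU(N)$ with $2N$ flavors. A version of our argument for that theory would need bounds like (13) for the instanton function continued beyond the unit disk.
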